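\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cc}{\mathrm{c.c.}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Sharp threshold for the Kolmogorov flow]{The sharp Sobolev stability threshold for the Kolmogorov flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

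\begin{abstract}
We study the two-dimensional Navier--Stokes equations with small viscosity $\nu$ near the Kolmogorov flow on a non-square torus. Chen, Jia, Wei and Zhang proved inviscid damping and enhanced dissipation estimates for vorticity perturbations of size $\nu^{1/3}$ in $H^3$, and conjectured that the exponent is sharp. We prove that their estimates hold for perturbations of size $\nu^\beta$ in $H^s$ if and only if $s\ge2$ and $\beta\ge1/3$. The stability proof uses time-averaged damping bounds and an $L^2$ form of vorticity depletion. For every $s$ and every $\beta<1/3$, we construct a finite chain of echoes that violates the inviscid damping estimate by a power of $\nu^{-1}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $0<\kappa<1$. On $\T_{2\pi\kappa}\times\T_{2\pi}$ we consider the Navier--Stokes equations for a vorticity of mean zero,
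\begin{equation}\label{NS}
\pa_t\Om-\nu\Delta\Om+U\cdot\nabla\Om=0,\qquad U=(-\pa_y,\pa_x)\Delta^{-1}\Om,\qquad \Om|_{t=0}=\Om_0 .
\end{equation}
The Kolmogorov flow is the solution $U=(e^{-\nu t}\cos y,0)$, $\Om=e^{-\nu t}\sin y$. For small $\nu$ it is metastable: nearby solutions become shear flows long before the viscous time $1/\nu$. The threshold problem asks how small and how smooth a perturbation must be for this to happen at the linear rates.

We write $P_0$ for the average in $x$, $f_{\neq}=P_{\neq}f=f-P_0f$, $\jb{a}=(1+a^2)^{1/2}$, and $\|\cdot\|$ for the $L^2$ norm. All constants may depend on $\kappa$.

\subsection{Statement of the main results}

\begin{theorem}\label{thm1}
There are $\epsilon,\epsilon_1,C>0$ such that, if $0<\nu\le\epsilon_1$ and
\[
\|\Om_0-\sin y\|_{H^2}\le\epsilon_1\nu^{1/3},
\]
then for all $t\ge0$
\begin{align}
\|\Om_{\neq}(t)\|&\le C\big(\nu^{1/3}+\jb{\nu t^3}^{-1}\big)e^{-\epsilon\nu^{1/2}\min(t,\nu^{-1})-\nu t}\|P_{\neq}\Om_0\|_{H^2},\label{m1}\\
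\|U_{\neq}(t)\|&\le C\big(\nu^{1/3}+\jb{t}^{-1}\big)e^{-\epsilon\nu^{1/2}\min(t,\nu^{-1})-\nu t}\|P_{\neq}\Om_0\|_{H^2},\label{m2}\\
\|\Om(t)-e^{-\nu t}\sin y\|&\le Ce^{-\nu t/2}\|\Om_0-\sin y\|_{H^2}.\label{m3}
\end{align}
\end{theorem}

This is the main theorem of Chen, Jia, Wei and Zhang \cite{CJWZ} with $H^2$ in place of $H^3$. The next result shows that no amount of Sobolev regularity allows a smaller exponent.

\begin{theorem}\label{thm2}
Let $s\ge0$ and $\beta<1/3$. For every sufficiently small $\nu$ there are a trigonometric polynomial $\Om_0$ with $0<\|\Om_0-\sin y\|_{H^s}\le\nu^\beta$ and a time $t\le\nu^{-1/3}$ such that
\[
\|U_{\neq}(t)\|\ge\nu^{-1/15}\big(\nu^{1/3}+\jb t^{-1}\big)\|\Om_0-\sin y\|_{H^s}.
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $s\ge0$ and $\beta\in\mathbb R$. The statement of Theorem \ref{thm1}, with $H^s$ in place of $H^2$ and $\epsilon_1\nu^\beta$ in place of $\epsilon_1\nu^{1/3}$, is true if and only if $s\ge2$ and $\beta\ge1/3$.
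\end{corollary}

We add three comments.
\begin{itemize}
\item[1.] The authors of \cite{CJWZ} expected the exponent $1/3$ to be sharp in Sobolev spaces, and suggested that $H^3$ is optimal too. Corollary \ref{cor} confirms the first expectation and identifies $H^2$ as the optimal space.
\item[2.] The threshold problem is also formulated in \cite{CJWZ} with the pure decay $\jb t^{-1}$ of the velocity. Theorem \ref{thm2} gives $\beta\ge1/3$ for that formulation as well. We do not remove the additive term $\nu^{1/3}$ from \eqref{m2}.
\item[3.] What fails in Theorem \ref{thm2} is inviscid damping. We do not decide whether enhanced dissipation alone persists for some $\beta<1/3$.
\end{itemize}

\subsection{Background and related work}

The metastability of the Kolmogorov flow was studied by Beck and Wayne \cite{BW}. Wei, Zhang and Zhao \cite{WZZ} proved linear inviscid damping and enhanced dissipation, and nonlinear stability for $\beta>2/3$. The exponent $1/3$ was reached in \cite{CJWZ} by means of sharp vorticity depletion estimates. Beekie, Chen and Jia \cite{BCJ} extended the inviscid linear estimates to general non-monotone shear flows. For the Couette flow, the exponent $1/3$ is due to Masmoudi and Zhao \cite{MZ}, and Wei and Zhang \cite{WZ1} obtained it for $H^2$ vorticity.

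On the side of instability, Li, Masmoudi and Zhao \cite{LMZ} showed that the exponent $1/2$ is optimal for rough perturbations of the Couette flow. Echo chains were constructed by Bedrossian \cite{Bed} for the Vlasov--Poisson equation and by Deng and Masmoudi \cite{DM} for the Euler equations near the Couette flow. Deng and Zillinger \cite{DZ} analyzed them as a linear mechanism around a traveling wave. Recently Zhao and Zi \cite{ZZ} used an echo cascade to prove that $1/3$ is the sharp Sobolev exponent for the Vlasov--Poisson--Landau equation, in the sense of inflation of high norms. We know of no earlier proof that $1/3$ is sharp for a shear flow of the Navier--Stokes equations.

\subsection{Main ideas and outline of the proof}

\subsubsection{Stability in $H^2$}
We follow the quasilinear scheme of \cite{WZ2,CJWZ}. The perturbation is split into a damped solution $\om_L$ of the linearized Euler equation and a remainder of size $\nu^{2/3}$. The linear estimates that we take from \cite{CJWZ} are stated where they are used. With one derivative less, four changes are needed.
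\begin{itemize}
\item The perturbation of the shear is absorbed in a multiplier, not in a change of variables.
\item Two error terms decay only like $1/t$. A time-averaged damping estimate makes them integrable.
\item Transport by $\om_L$ becomes perturbative only at time $\nu^{-2/9}$, not $\nu^{-1/6}$. We cross the gap by alternating energy and space-time estimates.
\item The reaction term is decomposed by its distance to the critical points, so that depletion in $L^2$ suffices.
\end{itemize}

\subsubsection{Instability above the threshold}
Let $T$ be slightly smaller than $\nu^{-1/3}$ and $R=T^\delta$. We take a smooth wave of amplitude $R/T$ and add a tiny wave whose $x$-frequency is $J$ times larger. Each echo lowers the frequency by one step and multiplies the amplitude by about $R$. A fixed number of echoes therefore compensates any Sobolev norm. The mechanism is that of \cite{Bed,DM,DZ}, and as in \cite{ZZ} the first wave is already mixed at time zero.

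The difficulty is that longer chains can amplify errors by a factor $e^{cR}$. We give the $j$-th mode the weight $(CR)^{|j|}$. Echoes that lower $|j|$ then contract. Echoes that raise $|j|$ are large, but they create waves which have passed their critical time and carry almost no velocity. The weight loses only a constant $C^J$ against the true growth, so a first order approximation of the chain is enough.

\subsubsection{Organization of the paper}
Section \ref{s2} reduces Theorem \ref{thm1} to five propositions, which are proved in Sections \ref{s3}--\ref{s6}. Theorem \ref{thm2} is proved in Section \ref{s7} and Corollary \ref{cor} in Section \ref{s8}.

\section{Main propositions and proof of Theorem \ref{thm1}}\label{s2}

\subsection{The perturbation equation and the norms}
From now on $\tilde t$ denotes the time variable of \eqref{NS}. We set $t=(1-e^{-\nu\tilde t})/\nu$ and replace $\Om$ by $e^{\nu\tilde t}\Om$. This gives
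\[
\pa_t\Om+U\cdot\nabla\Om=\nu_t(\Delta+1)\Om,\qquad \nu_t=\nu/(1-\nu t).
\]
We use the times
\[
T_0=\nu^{-2/9},\qquad T_1=\nu^{-4/9},\qquad T_2=(1-e^{-1})/\nu .
\]
For $t\le T_2$, that is for $\tilde t\le1/\nu$, we have $t\le\tilde t\le et$ and $\nu\le\nu_t\le e\nu$.

Put $\varepsilon=\|\Om_0-\sin y\|_{H^2}\le\epsilon_1\nu^{1/3}$ and $\delta_0=\|P_{\neq}\Om_0\|_{H^2}$. Let $\bar U=\cos y+\bar u$ solve $\pa_t\bar U=\nu_t(\pa_y^2+1)\bar U$ with $\bar U(0)=V:=P_0U^x|_{t=0}$. For $t,t'\le T_2$,
\begin{equation}\label{shear}
\|\bar u(t)\|_{H^3}\lesssim\varepsilon,\qquad \|\bar U(t)-\bar U(t')\|_{L^\infty}\lesssim\varepsilon\nu|t-t'|.
\end{equation}
The perturbation $\om=\Om+\bar U'$ has initial value $\om_0=P_{\neq}\Om_0$ and satisfies
\begin{equation}\label{pert}
\cL\om+u\cdot\nabla\om=0,\qquad \cL=\pa_t-\nu_t(\Delta+1)+\bar U\pa_x-\bar U''\pa_x\Delta^{-1}.
\end{equation}
Here and below, a vorticity $\om_\bullet$ has stream function $\psi_\bullet=\Delta^{-1}\om_\bullet$ and velocity $u_\bullet=(-\pa_y,\pa_x)\psi_\bullet$.

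For $k\in\kappa^{-1}\Z$, let $f_k$ be the Fourier coefficient of $f$ in $x$ and $\cL_k$ the corresponding operator. Nonzero frequencies satisfy $|k|>1$. Put $\Delta_k=\pa_y^2-k^2$ and $\|f\|_{H^s_k}=\|(-\Delta_k)^{s/2}f\|$. On a time interval $I$ we define
\begin{align*}
\|f\|_{K_k}&=|k|\,\big\||\sin y|^{1/2}(\pa_y,k)\Delta_k^{-1}f\big\|_{L^2L^2},\\
\|f\|_{X_k}&=\|f\|_{L^\infty L^2}+\nu^{1/2}\|f\|_{L^2H^1_k}+|k|^{1/2}\|f\|_{L^2H_k^{-1}}+\|f\|_{K_k},\\
\|f\|_{Z_k}&=\nu^{1/2}\|f\|_{L^\infty L^2}+\nu^{1/2}\|f\|_{L^2H^1_k}+|k|\|f\|_{L^2H_k^{-1}},\\
\|F\|_{N_k}&=\inf\big\{\|F_1\|_{L^1L^2}+\nu^{-1/2}\|(F_2,F_3)\|_{L^2L^2}+|k|^{-1/2}\|F_4\|_{L^2H^1_k}\big\}.
\end{align*}
The infimum is over the decompositions $F=F_1+\pa_yF_2+ikF_3+F_4$. For $k=0$, the terms containing $k$ and the function $F_4$ are omitted. The norms $X$ and $N$ are the $\ell^2_k$ sums of $X_k$ and $N_k$. Note that $\|f\|_{K_k}\le\|f\|_{Z_k}$ and $\|f\|_{X_k}\lesssim\|f\|_{L^\infty L^2}+\|f\|_{Z_k}$.

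If $u$ is the velocity of $f$, interpolation gives (see \cite[Lemma 6.1]{CJWZ})
\begin{equation}\label{int}
\begin{gathered}
\nu^{1/6}\|\pa_xu\|_{L^2L^2}+\nu^{1/6}\|u_{\neq}\|_{L^2L^\infty}+\nu^{1/4}\|f_{\neq}\|_{L^2L^2}\lesssim\|f_{\neq}\|_X,\\
\|u^y_k\|_{L^2L^\infty}\lesssim\|f_k\|_{X_k},\qquad \|u_k\|_{L^\infty}\lesssim\|f_k\| .
\end{gathered}
\end{equation}
Since $u\cdot\nabla f=\operatorname{curl}(u_{\neq}\cdot\nabla u+P_0u^x\,\pa_xu)$, it follows that
\begin{equation}\label{nl}
\|u\cdot\nabla f\|_N\lesssim\nu^{-2/3}\|f\|_{L^\infty L^2}\|f_{\neq}\|_X .
\end{equation}

\begin{proposition}\label{pST}
Let $L\ge1$ and $\nu\le\nu_0(L)$. If $I\subset[0,T_2]$ has left endpoint $t'$ and length at most $L\nu^{-1/2}$, then
\begin{equation}\label{st}
\|f\|_{X_k(I)}\le C\big(\|f(t')\|+\|\cL_kf\|_{N_k(I)}\big),
\end{equation}
with $C$ independent of $k$ and $L$. If $I\subset[0,\nu^{-1/2}]$, then
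\begin{equation}\label{free}
\|\cL_kf-(\pa_t+ikV)f\|_{N_k(I)}\le C\|f\|_{Z_k(I)}.
\end{equation}
\end{proposition}

\subsection{Quasilinear approximation}
Let $B=\cos y\,(1+\Delta_l^{-1})$, $\mu=\nu^{1/3}t$ and $M_l=\|\om_{0,l}\|_{H^2_l}$. For $0<|l|\le\nu^{-1/6}$ we put
\[
w_l=e^{-iltB}\om_{0,l},\qquad g_l=e^{ilt\cos y}w_l,\qquad \fg_l=\exp\big(-\tfrac13l^2\mu^3\sin^2y-\nu|l|t^2\big),
\]
and define
\[
\om_L=\sum_{0<|l|\le\nu^{-1/6}}e^{il(x-tV)}p_l,\qquad p_l=\fg_lg_l,\qquad Er=\cL\om_L+u_L\cdot\nabla\om_L .
\]

\begin{proposition}\label{pApp}
For $t\le T_1$, $n\in\{0,1\}$ and $j\in\{0,1,2\}$,
\begin{gather}
\|(|\sin y|+\nu^{1/3})^n\pa_y^jp_l\|\lesssim|l|^{j-2}\jb\mu^{\frac32(j-2-n)}M_l,\label{p}\\
|u_L^y|\lesssim(\jb t^{-3/2}+\nu^{1/2})\delta_0,\quad |u_L^x|\lesssim(\jb t^{-1}|\sin y|^{1/2}+\jb t^{-5/4}+\nu^{1/2})\delta_0,\label{uL}\\
|\nabla u_L|\lesssim\jb\mu^{-9/4}\delta_0 .\label{duL}
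\end{gather}
Moreover,
\begin{equation}\label{Er}
\|Er\|_{L^1([0,\nu^{-1/3}];L^2)}+\|Er\|_{N([0,T_1])}\lesssim\nu^{1/3}\delta_0 .
\end{equation}
\end{proposition}

The remainder $\om_e=\om-\om_L$ satisfies $\|\om_e(0)\|\lesssim\nu^{1/3}\delta_0$ and
\begin{equation}\label{rem}
\cL\om_e+(u_L+u_e)\cdot\nabla\om_e+u_e\cdot\nabla\om_L+Er=0 .
\end{equation}

\begin{proposition}\label{pRe}
Let $I\subset[0,T_1]$. If $\cL z=u_e\cdot\nabla\om_L$ on $I$ and $z$ vanishes at the left endpoint, then $\|z\|_{X(I)}\lesssim\nu^{-1/3}\delta_0\|\om_e\|_{X(I)}$.
\end{proposition}

\begin{proposition}\label{pE}
For $t\le T_1$ we have $\|\om_e(t)\|\lesssim\nu^{1/3}\delta_0$.
\end{proposition}

\begin{proposition}\label{pL}
There is $c>0$ such that, for $T_1\le t\le T_2$,
\[
\|\om(t)\|+e^{c\nu^{1/2}t}\|\om_{\neq}(t)\|\lesssim\nu^{1/3}\delta_0 .
\]
\end{proposition}

\subsection{Proof of Theorem \ref{thm1}}
For $t\le T_1$, \eqref{p} and \eqref{uL} give $\|\om_L\|\lesssim\jb{\nu t^3}^{-1}\delta_0$ and $\|u_L\|\lesssim\jb t^{-1}\delta_0$. With \eqref{shear} and Propositions \ref{pE} and \ref{pL}, this proves the theorem for $\tilde t\le1/\nu$.

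For $\tilde t\ge1/\nu$ we return to the original variables, in which the shear is $e^{-\nu\tilde t}\bar U$. By parabolic smoothing, $\|\bar U-\cos y\|_{H^4}\lesssim\epsilon_1\nu^{1/3}$ and $\|\pa_{\tilde t}\bar U\|_{H^2}\lesssim\epsilon_1\nu^{4/3}$. Under these hypotheses, \cite[Proposition 2.11]{CJWZ} states that a mean zero solution $\om$ of the linearized equation with source $\operatorname{curl}G$ satisfies
\[
Y\lesssim\|\om_{\neq}(1/\nu)\|+\mathcal G,\qquad \|e^{\nu\tilde t/2}\om\|_{L^\infty L^2}\lesssim\|\om(1/\nu)\|+\mathcal G
\]
on every interval starting at $1/\nu$. Here $\mathcal G=\nu^{-1/2}\|e^{\nu\tilde t}G\|_{L^2L^2}$ and
\[
Y=\|e^{\nu\tilde t}\om_{\neq}\|_{L^\infty L^2}+\nu^{1/6}\|e^{\nu\tilde t/2}\pa_xu\|_{L^2L^2}+\nu^{1/6}\|e^{\nu\tilde t/2}u_{\neq}\|_{L^2L^\infty}.
\]
For $G=-u\cdot\nabla u$ we have $\mathcal G\lesssim\nu^{-2/3}\|e^{\nu\tilde t/2}\om\|_{L^\infty L^2}Y$, as in \eqref{nl}. Since $\|\om(1/\nu)\|\lesssim\epsilon_1\nu^{2/3}$, a continuity argument absorbs $\mathcal G$. This gives \eqref{m1}--\eqref{m3} for $\tilde t\ge1/\nu$. \qed

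\section{Estimates for the linearized equations}\label{s3}

\subsection{Proof of Proposition \ref{pST}}
For $k=0$, \eqref{st} is the energy estimate for the heat equation. For $k\ne0$ we use Proposition 6.1 of \cite{CJWZ}, together with the energy estimate of Lemma 6.2 there. They give $\epsilon_0>0$ with the following property. If $\|V_1-\cos y\|_{H^4}\le\epsilon_0$, then \eqref{st} holds for the operator $\pa_t-\nu\Delta+V_1\pa_x(1+\Delta^{-1})$ on intervals of length at most $1/\nu$, with the weight $|V_1'|$ in place of $|\sin y|$.

We apply this with viscosity $\nu_{t'}$ and $V_1=\cos y+\exp(\nu^{1/2}\pa_y^2)\bar u(t')$. By \eqref{shear}, $\|V_1-\cos y\|_{H^4}\lesssim\nu^{1/12}$. Since $|V_1'+\sin y|\lesssim\nu^{1/3}$, \eqref{int} shows that the two weights give equivalent norms. The difference of the two operators is
\[
(\bar U-V_1)\pa_x-(\bar U''+V_1)\pa_x\Delta^{-1}-\nu_t-(\nu_t-\nu_{t'})\Delta .
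\]
On $I$ we have $|\bar U-V_1|\lesssim L\nu^{5/6}$, $|\bar U''+V_1|\lesssim\nu^{1/3}$ and $\nu_t-\nu_{t'}\lesssim L\nu^{3/2}$. We put the first three terms in $L^1L^2$ and the last in divergence form. The difference then maps $X_k$ to $N_k$ with norm $O(L^{3/2}\nu^{1/12})$, which proves \eqref{st}.

For \eqref{free}, write
\[
\cL_k-(\pa_t+ikV)=-\nu_t\Delta_k+ik\cos y\,\Delta_k^{-1}-\nu_t+ik(\bar U-V)-ik\bar u''\Delta_k^{-1}.
\]
The first term is in divergence form and the second is of type $F_4$. The others are bounded in $L^1L^2$ by \eqref{shear}. \qed

\subsection{The linearized Euler equation in $H^2$}
Fix $k\neq0$ and $f\in H^2$. Put
\begin{gather*}
M=\|f\|_{H^2_k},\qquad w=e^{-iktB}f,\qquad \phi=\Delta_k^{-1}w,\qquad g=e^{ikt\cos y}w,\\
\tau=k^2+|k|t,\qquad \Gamma_0=\pa_y-ikt\sin y .
\end{gather*}
Lemmas 5.4 and 5.5 of \cite{CJWZ} state that, for $0\le s\le2$,
\begin{equation}\label{E1}
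\tau^s\|w\|_{H_k^{-s}}+\|g\|_{H^s_k}\lesssim\|f\|_{H^s_k},\qquad \|\Gamma_0\phi\|_{H^1_k}+\|\Gamma_0\pa_y\phi\|\lesssim\tau^{-1}M .
\end{equation}
In particular $\|\phi\|\lesssim\tau^{-2}M$ and $\|\phi\|_{L^\infty}\lesssim|k|^{-1/2}\tau^{-3/2}M$.

\begin{lemma}\label{lE}
With $d=|\sin y|+\tau^{-1/2}$, we have
\begin{gather}
\|d^{-2}g\|+\|d^{-1}g'\|\lesssim M,\qquad |\pa_y\phi|\lesssim\tau^{-1}d^{1/2}M,\label{E2}\\
\int_0^\infty\big(\|\Gamma_0\phi\|+|k|t\|\phi\|_{H_k^{-1}}\big)\,dt\lesssim k^{-2}M.\label{E3}
\end{gather}
\end{lemma}

\begin{proof}
We prove \eqref{E2} for $|y|\le\pi/2$; the argument near $\pi$ is the same. Let $r=\tau^{-1/2}$ and $\Psi\in C_c^\infty(-1,1)$. The function $e^{ikt\cos y}\Psi(y/r)$ has $H^2_k$ norm $O(r^{-3/2})$. Hence \eqref{E1} gives $|\int g\Psi(y/r)\,dy|\lesssim r^{5/2}M$. Also $g=g(0)+g'(0)y+O(|y|^{3/2}M)$. Taking $\Psi$ even and then odd, we get
\[
|g(0)|\lesssim r^{3/2}M,\qquad |g'(0)|\lesssim r^{1/2}M .
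\]
Hardy's inequality for $g-g(0)-g'(0)y$ now gives the first bound.

The function $q=e^{ikt\cos y}\pa_y\phi$ satisfies $\|q'\|\lesssim r^2M$. An integration by parts gives $|\int q\Psi(y/r)\,dy|\lesssim r^{-1/2}\|\phi\|\lesssim r^{7/2}M$. Thus $|q(0)|\lesssim r^{5/2}M$, and the second bound follows.

For \eqref{E3} we may take $k>0$ and use $\sigma=kt$ as time. Lemmas 5.1 and 5.2 of \cite{CJWZ} provide a function $w_1$, obtained by applying a second order operator to $w$, with the following properties. First,
\[
(\pa_\sigma+iB)w_1=-4\sigma k^2\Lambda_3w,\qquad w_1(0)=\Delta_kf,
\]
where $\Lambda_3$ is a Fourier multiplier with symbol $O((k^2+n^2)^{-2})$. Second, for $\sigma\ge k^2$,
\[
\sigma^2\|\phi\|_{H_k^{-2/5}}+\sigma\|\Gamma_0\phi-i\sigma\sin y\,\Delta_k^{-1}\phi\|_{H^{3/5}_k}\lesssim\|w_1\|_{H_k^{-2/5}} .
\]
The source is bounded in $H^1_k$ by $Ck\sigma\tau^{-2}M$, so its $L^2_\sigma H^1_k$ norm is $O(M)$. Letting $\nu\to0$ in the estimate quoted in the proof of Proposition \ref{pST}, with $V_1=\cos y$, we obtain
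\[
\|w_1\|_{L^\infty_\sigma L^2}+\|w_1\|_{L^2_\sigma H_k^{-1}}\lesssim M .
\]
By interpolation $\|w_1\|_{L^5_\sigma H_k^{-2/5}}\lesssim M$. Therefore
\[
\int_{k^2}^\infty\big(\|\Gamma_0\phi\|+\sigma\|\phi\|_{H_k^{-1}}\big)d\sigma\lesssim k^{-3/5}\int_{k^2}^\infty\sigma^{-1}\|w_1\|_{H_k^{-2/5}}\,d\sigma\lesssim k^{-1}M .
\]
For $\sigma\le k^2$ the integrand is $O(k^{-3}M)$ by \eqref{E1}. This proves \eqref{E3}.
\end{proof}

\section{The approximate solution}\label{s4}

We prove Proposition \ref{pApp}. The index $l$ is dropped when possible, and we use the notation of Lemma \ref{lE} with $k=l$. For $t\le T_1$ we have $\nu^{1/3}\lesssim\jb\mu^{-3}$ and $\nu t^2\le1$. Also $\tau\gtrsim|l|\jb t$ and $\sum|l|^{-1}M_l\lesssim\delta_0$.

\subsection{The profile}
For $\mu\le1$, \eqref{p} follows from $|\pa_y^j\fg|\lesssim|l|^j$ and $\|g\|_{H^2_l}\lesssim M$. For $\mu\ge1$ put $r=(|l|\mu^{3/2})^{-1}$. Then
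\[
|\pa_y^j\fg|\lesssim r^{-j}\exp\big(-\tfrac16r^{-2}\sin^2y-\nu|l|t^2\big),\qquad \tau^{-1}\le r^2\nu|l|t^2 .
\]
So the exponential converts each factor $d$ or $|\sin y|$ into a factor $r$, and \eqref{p} follows from \eqref{E2}. Since $\|\nabla u_{L,l}\|_{L^\infty}\lesssim\|p_l\|_{L^\infty}\lesssim|l|^{-3/2}\jb\mu^{-9/4}M_l$, we also get \eqref{duL}.

\subsection{The velocity}
Write $\om_{L,l}=\fm w$, where $\fm=e^{-ilt\bar u(0)}\fg$. Then
\[
\psi_{L,l}=\fm\phi+c,\qquad c=\Delta_l^{-1}\big(\fm''\phi-2(\fm'\phi)'\big).
\]
We have $\|\fg\|_{L^1}\lesssim(|l|\mu^{3/2})^{-1}$, $\|\fg'\|_{L^1}\lesssim1$ and $\|\fg''\|_{L^1}\lesssim|l|\mu^{3/2}$. With \eqref{shear}, this gives
\[
\|\fm'\|_{L^\infty}+|l|^{-1}\|\fm''\|_{L^\infty}\lesssim|l|(\mu+\mu^3),\qquad \|\fm'\|_{L^\infty}+\|\fm''\|_{L^1}\lesssim|l|\jb\mu^{3/2}.
\]
The operator $(\pa_y,l)\Delta_l^{-1}$ is bounded from $L^1$ to $L^\infty$, and $(\pa_y,l)\pa_y\Delta_l^{-1}$ is bounded on $L^\infty$. Hence
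\begin{gather}
\|c\|_{H^1_l}\lesssim|l|(\mu+\mu^3)\tau^{-2}M,\label{c1}\\
\|(\pa_y,l)c\|_{L^\infty}+\|(\fm',l)\phi\|_{L^\infty}\lesssim|l|\jb\mu^{3/2}\|\phi\|_{L^\infty}\lesssim|l|^{-1}(\jb t^{-3/2}+\nu^{1/2})M .\notag
\end{gather}
The last bound and the estimate for $\pa_y\phi$ in \eqref{E2} prove \eqref{uL}.

For $\mu\le1$ we also have $|\fm'''|\lesssim|l|^3\mu+|l|t|\pa_y^3\bar u(0)|$. Thus $\|\fm''\zeta+2\fm'\zeta'\|_{H^1_l}\lesssim|l|\mu\|\zeta\|_{H^2_l}$, and by duality
\begin{equation}\label{c2}
\|c\|\lesssim|l|\mu\|\phi\|_{H_l^{-1}}\qquad(\mu\le1).
\end{equation}

\subsection{The error}
A direct computation gives $\cL_l\om_{L,l}=il\cos y\,c+e$, where
\begin{align*}
e={}&-il\bar u''\psi_{L,l}+e^{-iltV}\big[il(\bar U-V)-2\nu|l|t+l^2t^2(\nu_tV'^2-\nu\sin^2y)\big]p\\
&-\nu_te^{-iltV}\big[p''-2iltV'p'-(iltV''+l^2-1)p\big].
\end{align*}
We have $|\nu_tV'^2-\nu\sin^2y|\lesssim\nu^{4/3}(|\sin y|+\nu^{1/3})$. By \eqref{p} and \eqref{c1},
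\[
\|e\|\lesssim\big(\nu^{1/3}\jb\mu^3\jb t^{-2}+\nu+\nu t\jb\mu^{-3}+\nu^{4/3}t^2\jb\mu^{-9/2}\big)M .
\]
The integral over $[0,T_1]$ is $O(\nu^{1/3}M)$. On $[0,\nu^{-1/3}]$, the term $il\cos y\,c$ has $L^1L^2$ norm $O(\nu^{1/3}M)$ by \eqref{c2} and \eqref{E3}. On $[\nu^{-1/3},T_1]$ we treat it as a source of type $F_4$. By \eqref{c1},
\[
|l|^{1/2}\|c\|_{L^2H^1_l}\lesssim\nu T_1^{3/2}M=\nu^{1/3}M .
\]

For the quadratic term let $\Gamma=\pa_y+tV'\pa_x$, so that
\[
u_L\cdot\nabla\om_L=\pa_x\psi_L\,\Gamma\om_L-\Gamma\psi_L\,\pa_x\om_L .
\]
The $l$-th modes of $\Gamma\om_L$ and $\pa_x\om_L$ are $O(M_l)$ in $L^\infty$. The $m$-th mode of $\Gamma\psi_L$ is
\[
\fm\Gamma_0\phi+e^{-imt\bar u(0)}\fg'\phi+c'+imtV'c .
\]
By \eqref{E3} and \eqref{c1}, the first three terms, as well as $m\psi_{L,m}$, are $O(|m|^{-1}M_m)$ in $L^1([0,T_1];L^2)$. In the last term we move $V'$ to the other factor:
\[
|m|t\|c_m\|_{L^\infty}\|lV'p_l\|\lesssim\jb t^{-1}(\mu+\mu^3)\jb\mu^{-9/2}M_m|l|^{-1}M_l .
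\]
The time integral of the coefficient is bounded. Young's inequality gives $\|u_L\cdot\nabla\om_L\|_{L^1L^2}\lesssim\delta_0^2$, and \eqref{Er} follows. \qed

\section{Control of the reaction term}\label{s5}

\subsection{A non-resonant transport estimate}
The following lemma is a localized version of the non-resonance argument of \cite{WZ2} and \cite[Section 9]{CJWZ}. Its last assertion is used only in Section \ref{s7}.

\begin{lemma}\label{lT}
Let $0<\rho\le1$, and let $Q$ be an interval of length $\sim\rho$ such that $|V'|\sim\rho$ on a $c\rho$-neighborhood $\widetilde Q$ of $Q$. Let $l,m\ne0$ and $k=l+m$. Suppose that $\Phi(t,\cdot)$ is supported in $Q$, and that
\[
(\pa_t+ikV)h=e^{-iltV}\Phi,\qquad h(t')=0,
\]
on an interval with left endpoint $t'\ge0$. With $P=\|\Phi\|_{L^2H^1_m}$, we have
\begin{gather}
\rho^{1/2}\|h\|_{L^\infty L^2}+\rho|k|\|h\|_{L^2H_k^{-1}}\lesssim P/|m|,\label{T1}\\
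\|h(t)\|_{H^1_k}\lesssim\big(t^{1/2}+\rho^{-1/2}(1+|l|/|m|)(1+\rho t)\big)P.\label{T2}
\end{gather}
If $\rho=1$, $lm>0$ and $t'>0$, then also
\begin{equation}\label{T3}
|k|\|h\|_{L^2H_k^{-1}}\lesssim t'^{-1/2}P.
\end{equation}
\end{lemma}

\begin{proof}
Use $v=V(y)$ as coordinate on $\widetilde Q$, and let a hat denote the Fourier transform in $v$. Then
\[
\hat h(t,\eta-kt)=\int_{t'}^t\hat\Phi(t'',\eta-mt'')\,dt'',\qquad |\hat h(t,\eta-kt)|\le H(\eta):=\int|\hat\Phi(t'',\eta-mt'')|\,dt''.
\]
Apply the Cauchy--Schwarz inequality with the weight $m^2+\rho^2(\eta-mt'')^2$, whose reciprocal has integral $\pi/(\rho m^2)$. This gives $\|H\|\lesssim P/|m|$, and hence the bound for $\|h\|_{L^\infty L^2}$.

Let $k\ne0$ and $b=|k|+1/\rho$. Choose a cutoff $\zeta$ at scale $\rho$, supported in $\widetilde Q$ and equal to one on $Q$. For $\varphi\in H^1$ we have $b\|\varphi\|_{L^2(\widetilde Q)}\lesssim(b/|k|)^{1/2}\|\varphi\|_{H^1_k}$. Therefore
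\[
\|(b,\rho\pa_v)(\zeta\varphi/V')\|^2_{L^2(dv)}\lesssim\frac{b}{\rho|k|}\|\varphi\|_{H^1_k}^2,
\]
and by duality
\begin{equation}\label{T4}
\|h(t)\|_{H_k^{-1}}^2\lesssim\frac b{\rho|k|}\int\frac{|\hat h(t,\eta-kt)|^2}{b^2+\rho^2(\eta-kt)^2}\,d\eta .
\end{equation}
Integrating in $t$, we get $\|h\|_{L^2H_k^{-1}}\lesssim(\rho|k|)^{-1}\|H\|$. This proves \eqref{T1}.

The function $q=e^{iltV}h$ satisfies $(\pa_t+imV)\pa_yq=\pa_y\Phi-imV'q$. Hence $\|\pa_yq(t)\|\lesssim t^{1/2}P+|m|\rho t\|h\|_{L^\infty L^2}$, and \eqref{T2} follows.

For \eqref{T3} we may assume $l,m>0$. If $t''\le t$, then $(\eta-mt'')-(\eta-kt)\ge lt$. The region $|\eta-kt|\ge lt/2$ in \eqref{T4} contributes to $k^2\|h\|^2_{L^2H_k^{-1}}$ at most
\[
Ck^2\|H\|^2/(l^2t')\lesssim P^2/t'.
\]
In the complementary region, $|\eta-mt''|\ge t'/2$ for all $t''\in[t',t]$. There
\[
|\hat h(t,\eta-kt)|^2\lesssim\frac1{mt'}\int(\eta-mt'')^2|\hat\Phi(t'',\eta-mt'')|^2\,dt'',
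\]
and \eqref{T4} gives the same bound.
\end{proof}

\subsection{Proof of Proposition \ref{pRe}}
Write $X_m=\|\om_{e,m}\|_{X_m(I)}$ and
\[
u_e\cdot\nabla\om_L=u_e^x\pa_x\om_L+u_e^y\Gamma\om_L-tV'u_e^y\pa_x\om_L .
\]
Choose a partition of unity with one function supported in $|\sin y|\le2\nu^{1/3}$ and, for each dyadic $\rho\in[\nu^{1/3},1]$, at most four functions $\chi_\rho$ supported in intervals $Q$ on which $|\sin y|\sim\rho$. Since $|V'+\sin y|\lesssim\epsilon_1\nu^{1/3}$, Lemma \ref{lT} applies to these intervals.

Consider the first two terms, and the part of the third where $|\sin y|\le2\nu^{1/3}$. By \eqref{int} and \eqref{p}, their $L^1L^2$ norms are at most
\[
C\delta_0\big(\nu^{-1/3}+T_1^{1/2}+\nu^{1/3}T_1^{3/2}\big)\|\om_e\|_X\lesssim\nu^{-1/3}\delta_0\|\om_e\|_X .
\]
Proposition \ref{pST} takes care of them.

It remains to treat the sources $ilt\chi_\rho V'p_le^{-iltV}u^y_{e,m}$ in the modes $k=l+m$. Put
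\[
T_\rho=(\nu l^2\rho^2)^{-1/3},\qquad G=e^{t/T_\rho}\,ilt\chi_\rho V'p_l,\qquad \Phi=Gu^y_{e,m}.
\]
On $Q$ we have $\fg_l+\rho|\fg_l'|\lesssim e^{-c(t/T_\rho)^3}$. By \eqref{E1} and \eqref{E2}, the quantity $\|g_l\|_{L^2(Q)}+\rho\|g_l'\|_{L^2(Q)}$ is bounded both by $C(\rho^2+\tau^{-1})M_l$ and by $C(l^{-2}+\rho/|l|)M_l$. We use the first bound if $|l|\rho\le1$ and the second otherwise. This gives
\[
\sup_t\|G'\|\lesssim\gamma_\rho M_l,\qquad \gamma_\rho=1+\nu^{-1/3}\rho\min\{(|l|\rho)^{1/3},(|l|\rho)^{-2/3}\}.
\]
Next, $\|G\|_{L^\infty}\lesssim\rho^{1/2}\|G'\|$ and $\|(\pa_y,m)u^y_{e,m}\|_{L^2L^2(Q)}\lesssim\rho^{-1/2}X_m$. Together with \eqref{int}, this gives $P\lesssim\gamma_\rho M_lX_m$.

Let $h$ be as in Lemma \ref{lT}. Then $(\pa_t+ikV)(e^{-t/T_\rho}h)$ is the given source minus $T_\rho^{-1}e^{-t/T_\rho}h$. The latter has $L^1L^2$ norm at most $\|h\|_{L^\infty L^2}$. By Proposition \ref{pST}, the solution generated by this source is bounded in $X_k$ by
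\[
C\big(\|h\|_{L^\infty L^2}+\|e^{-t/T_\rho}h\|_{Z_k}\big).
\]
Because $|l|\le\nu^{-1/6}$, we have
\[
\nu^{1/2}T_\rho\le(|l|\rho)^{-1},\qquad \nu^{1/2}T_\rho^{1/2}\le|l|^{-1}\rho^{-1/2},\qquad \nu^{1/2}\rho T_\rho^{3/2}=|l|^{-1}.
\]
So \eqref{T1} and \eqref{T2} bound this solution by $C\rho^{-1}(|l|^{-1}+|m|^{-1})P$. Since $\sum_\rho\gamma_\rho/\rho\lesssim\nu^{-1/3}$, the total contribution to $\|z_k\|_{X_k}$ is at most
\[
C\nu^{-1/3}\sum_{l+m=k,\ l,m\ne0}(|l|^{-1}+|m|^{-1})M_lX_m .
\]
Young's inequality finishes the proof. \qed

\section{Nonlinear energy estimates}\label{s6}

\subsection{Proof of Proposition \ref{pE}}
Let $E=\|\om_e\|_{L^\infty([0,t];L^2)}$ with $t\le T_1$. By continuity, it suffices to prove $E\lesssim\nu^{1/3}\delta_0$ under the assumption $E\le\epsilon_1^{1/2}\nu^{2/3}$.

\smallskip
\emph{Step 1. Transport.} Let $\nu^{-1/6}\le T\le T_0$ and $I\subset[T,t]$. We have
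\[
u_L\cdot\nabla\om_e=\operatorname{curl}(u_L\cdot\nabla u_e)+O(|\nabla u_L||\nabla u_e|).
\]
By \eqref{duL}, the last term is $O(\epsilon_1E)$ in $L^1L^2$. By \eqref{uL},
\[
\nu^{-1/2}\|u_L\cdot\nabla u_e\|_{L^2(I;L^2)}\lesssim\nu^{-1/2}\delta_0\big(T^{-1}\|\om_e\|_{X(I)}+(T^{-3/4}+\nu^{1/2}T_1^{1/2})E\big).
\]
With \eqref{nl}, we conclude that
\begin{equation}\label{tr}
\|(u_L+u_e)\cdot\nabla\om_e\|_{N(I)}\lesssim\epsilon_1^{1/2}\|\om_e\|_{X(I)}+\epsilon_1(T_0/T)^{3/4}E .
\end{equation}

\emph{Step 2. The case $t\le T_0$.} Put $n=(\sum_k\|u^y_{e,k}\|_{L^\infty}^2)^{1/2}$. By \eqref{int} and \eqref{p},
\begin{equation}\label{crude}
\|u_e\cdot\nabla\om_L\|\lesssim\delta_0(\jb tn+\jb\mu^{-3}E),\qquad n\lesssim E,\qquad \|n\|_{L^2(I)}\lesssim\|\om_e\|_{X(I)}.
\end{equation}
Let $I=[T,2T]\cap[0,t]$ with $\nu^{-1/6}\le T\le T_0$. Then
\[
\delta_0\int_I\jb{t'}n\,dt'\lesssim\epsilon_1(T/T_0)^{3/2}\|\om_e\|_{X(I)}.
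\]
Proposition \ref{pST}, \eqref{Er} and \eqref{tr} therefore give
\begin{equation}\label{dy}
\|\om_e\|_{X(I)}\lesssim\nu^{1/3}\delta_0+(T_0/T)^{3/4}E .
\end{equation}

We now use the inner product $\jb{f,f'}_*=\jb{f,f'+\Delta^{-1}P_{\neq}f'}$, which is equivalent to that of $L^2$. For this product $\cos y\,\pa_x(1+\Delta^{-1})$ is skew-symmetric, and $\Delta+1$ is nonpositive on functions of mean zero. For a divergence-free field $v$,
\[
|\jb{v\cdot\nabla\om_e,\om_e}_*|=|\jb{v\om_e,\nabla P_{\neq}\psi_e}|\lesssim\|v\|_{L^4}\|\om_e\|^2 .
\]
Thus \eqref{rem} gives
\[
\frac d{dt}\|\om_e\|_*\lesssim\varepsilon\|\om_e\|+\|u_e\cdot\nabla\om_L\|+\|Er\| .
\]
We integrate, using $n\lesssim E$ on $[0,\nu^{-1/6}]$ and \eqref{dy} on the remaining dyadic intervals. This gives
\[
E\lesssim\nu^{1/3}\delta_0+\epsilon_1E+\epsilon_1\sum_{T\le T_0}(T/T_0)^{3/2}\big(\nu^{1/3}\delta_0+(T_0/T)^{3/4}E\big).
\]
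The dyadic sums are bounded, so $E\lesssim\nu^{1/3}\delta_0$.

\smallskip
\emph{Step 3. The case $t\ge T_0$.} On $I=[T_0,t]$, apply Propositions \ref{pST} and \ref{pRe}, \eqref{Er}, and \eqref{tr} with $T=T_0$. By Step 2,
\[
\|\om_e\|_{X(I)}\lesssim\nu^{1/3}\delta_0+\epsilon_1^{1/2}\|\om_e\|_{X(I)},
\]
which completes the proof. \qed

\subsection{Proof of Proposition \ref{pL}}
By \eqref{p} and Proposition \ref{pE}, $\|\om(T_1)\|\lesssim\nu^{1/3}\delta_0$. We argue by continuity, assuming $\|\om\|\le\epsilon_1^{1/2}\nu^{2/3}$. Let $I\subset[T_1,T_2]$ have left endpoint $t'$ and length at most $L\nu^{-1/2}$. Proposition \ref{pST} and \eqref{nl} give
\[
\|\om_{\neq}\|_{X(I)}\le C\|\om_{\neq}(t')\| .
\]
If $|I|=L\nu^{-1/2}$, then by \eqref{int} some $t''\in I$ satisfies $\|\om_{\neq}(t'')\|\le CL^{-1/2}\|\om_{\neq}(t')\|$. We apply the estimate again from $t''$ and fix $L$ large. It follows that $\|\om_{\neq}\|$ is at least halved across $I$.

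The homogeneous evolution of $P_0\om$ is a contraction in $L^2$. Hence, by \eqref{st} and \eqref{nl}, $\|P_0\om\|$ increases on $I$ by at most $C\|\om_{\neq}(t')\|$. These increments form a geometric series, which closes the argument. \qed

\section{The echo chain and proof of Theorem \ref{thm2}}\label{s7}

We may assume $\beta\ge0$. Fix $\delta>0$ with $(5+3s)\delta<\min(1-3\beta,1/100)$, and an integer $J\ge2$ with $\delta(J-1)\ge s$. Define $T$, $R$, $t_0$, $t_1$ and $a$ by
\[
R=T^\delta,\qquad \nu=T^{-3}R^{-12},\qquad t_0=R^3,\qquad t_1=T^{2/5},\qquad a=T^{-7/4}.
\]
Fix $\chi\in C_c^\infty(\pi/3,2\pi/3)$ with $0\le\chi\le1$ and $\chi=1$ on an interval $Q_0$.

All functions below have $x$-frequencies in $\ell\Z$, where $\ell\in\kappa^{-1}\mathbb N$ is a large constant. In this section $f_j$ denotes the mode of frequency $j\ell$. The data will have no zero mode, so $\bar U=V=\cos y$.

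Constants $C,C_0$ depend only on $\kappa$ and $\chi$. Constants $C_J,c_J$ may also depend on $J$, but not on $\ell$. Implicit constants may depend on everything except $T$, which is taken large last. We put $W=2C_0R$, with $C_0$ from Lemma \ref{lR} below.

\subsection{The background wave}
Let $\sigma=t+t_0$ and $\theta=\ell(x-\sigma\cos y)$.

\begin{lemma}\label{lB}
For $0\le t\le2T$ there is a function $\om_b=\frac RT(ge^{i\theta}+\cc)$, with $g(t,\cdot)$ supported in $\operatorname{supp}\chi$, such that for every $n$
\[
\|g-\chi\|_{C^n}\lesssim_n R^{-3},\qquad |u_b^x|\lesssim\frac R{T\sigma},\qquad |u_b^y|\lesssim\frac R{T\sigma^2}.
\]
The error $E_b=\cL\om_b+u_b\cdot\nabla\om_b$ has only modes $|j|\le2$, and $\|E_b\|_{L^1L^2}\lesssim R^2T^{-2}$.
\end{lemma}

\begin{proof}
Let $D=(\pa_y+i\ell\sigma\sin y)^2-\ell^2$ and $\varphi=\sum_{n=2}^N\sigma^{-n}\varphi_n(y)$. Then $D\varphi=\sum_{n\ge0}\sigma^{-n}g_n$, where
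\[
g_n=-\ell^2\sin^2y\,\varphi_{n+2}+i\ell(2\sin y\,\pa_y+\cos y)\varphi_{n+1}+(\pa_y^2-\ell^2)\varphi_n .
\]
We require $g_0=\chi$ and $ng_n=i\ell\cos y\,\varphi_{n+1}$ for $1\le n\le N-2$. This determines smooth functions $\varphi_n$ supported in $\operatorname{supp}\chi$, and gives
\[
\pa_tD\varphi+i\ell\cos y\,\varphi=O(\sigma^{-N}).
\]
Fix $N$ with $t_0^{1-N}\le1/T$. Put $\fg=\exp(-\nu\ell^2\sigma^3\sin^2y/3)$ and
\[
\psi_b=\tfrac RT(\fg\varphi e^{i\theta}+\cc),\qquad g=D(\fg\varphi).
\]
The difference $g-\fg D\varphi$ is $O(\nu\sigma^2)$, and its time derivative is $O(\nu\sigma)$. The term containing $\pa_t\fg$ cancels the leading viscous term. Thus $\cL\om_b=\frac RT\,O(\sigma^{-N}+\nu\sigma)$.

The field $\Gamma=\pa_y-\sigma\sin y\,\pa_x$ annihilates $\theta$. Therefore
\[
u_b\cdot\nabla\om_b=\pa_x\psi_b\Gamma\om_b-\Gamma\psi_b\pa_x\om_b=O(R^2T^{-2}\sigma^{-2}).
\]
Integration in time bounds $E_b$. The other bounds follow from the formulas.
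\end{proof}

Let $f$ have velocity $u_f$. The product $u_f^y\pa_y\om_b$ sends a mode $j\ne0$ of $f$ to the modes $j\pm1$. We denote by $\cD f$ the part that lowers $|j|$, and by $\cU f$ the part that raises $|j|$ plus the term $P_0u_f^x\,\pa_x\om_b$. If $\om$ solves \eqref{pert}, then $f=\om-\om_b$ satisfies
\begin{equation}\label{feq}
\cL f+\cD f+\cU f+F=0,\qquad F=E_b+(u_b+u_f)\cdot\nabla f+P_{\neq}u_f^x\,\pa_x\om_b .
\end{equation}

\subsection{The chain}
For $1\le j\le J$ put
\[
S_j=T+(J-j)t_0,\quad \theta_j=\ell\big(jx-(jt-S_j)\cos y\big),\quad D_j=j^2+(jt-S_j)^2\sin^2y .
\]
Then $\theta_j-\theta=\theta_{j-1}$ for $j\ge2$, and $(\pa_t+\cos y\,\pa_x)\theta_j=0$. The critical times $S_j/j$ increase as $j$ decreases, with gaps at least $T/J^2$. Let $T_*=S_1+1\le2T$.

Define $a_J=aR^{1-J}\chi$. For $2\le j\le J$, let $a_{j-1}=0$ for $t\le t_1$ and
\begin{equation}\label{aj}
\pa_ta_{j-1}=\frac RT\,\frac{j\sigma\sin y\,\chi}{D_j}\,a_j\qquad(t\ge t_1).
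\end{equation}
Finally put $\psi_j=-\ell^{-2}D_j^{-1}a_je^{i\theta_j}$ and $\om_c=\sum_{j=1}^J\Delta\psi_j+\cc$

\begin{lemma}\label{lC}
On $[t_1,T_*]$, for $1\le j\le J$,
\[
\|(\cL\om_c+\cD\om_c)_j\|_{L^1L^2}\le C_J\ell^{-1}aR^{1-j},\qquad \|\om_{c,j}\|_{K_{j\ell}}\lesssim aR^{1-j}.
\]
Moreover, $|\pa_x\psi_1|\ge c_Ja/\ell$ for $y\in Q_0$ and $|t-S_1|\le1$.
\end{lemma}

\begin{proof}
On $\operatorname{supp}\chi$, the $y$-derivatives of $D_j^{-1}$ are bounded by $C_J\jb{t-S_j/j}^{-2}$. Those of $\pa_tD_j^{-1}$ are bounded by $C_J\jb{t-S_j/j}^{-3}$. By induction in \eqref{aj},
\[
\|a_j\|_{L^\infty C^4}+\|\pa_ta_j\|_{L^1C^4}\le C_JaR^{1-j}.
\]
This gives the bound in $K_{j\ell}$.

All the $a_j$ are nonnegative and nondecreasing in time. Integrate \eqref{aj} over $|t-S_j/j|\le1$. For $y\in Q_0$ and $t\ge S_j/j+1$ we get $a_{j-1}(t)\ge c_JR\,a_j(S_j/j-1)$. Hence $a_1\ge c_Ja$ on $Q_0$ for $t\ge S_1-1$, which proves the last assertion.

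We have $\Delta\psi_j=(a_j+b_j)e^{i\theta_j}$, where
\[
b_j=-\big[i\ell^{-1}(jt-S_j)(2\sin y\,\pa_y+\cos y)+\ell^{-2}\pa_y^2\big](a_j/D_j).
\]
The terms $\pa_tb_j$ and $\cos y\,\pa_x\psi_j$ are bounded in $L^1L^2$ by $C_J\ell^{-1}aR^{1-j}$. The viscous term is $O(\nu T^3aR^{1-j})$. For $j<J$,
\[
(\cD\om_c)_je^{ij\ell x}=-\frac RT\,\frac{(j+1)a_{j+1}}{D_{j+1}}\big(\sigma\sin y\,\bar g+i\ell^{-1}\bar g'\big)e^{i\theta_j}.
\]
By \eqref{aj} and Lemma \ref{lB}, this cancels $\pa_ta_j\,e^{i\theta_j}$ up to an error $O(R^{-3}aR^{1-j})$ in $L^1L^2$. This proves the first bound.
\end{proof}

\subsection{The initial layer}
Let $\om^a=\om_b+\om_c$, and let $\Pi$ be the projection on the $y$-frequencies $|n|\le2\ell T$. We let $\om$ solve \eqref{pert} with $\om_0=\Pi\om^a(0)$, that is, $\Om_0=\sin y+\om_0$. By the choice of $J$,
\begin{equation}\label{data}
\|\om_0\|_{H^s}\lesssim RT^{-1}t_0^s+aR^{1-J}T^s\lesssim R^{1+3s}T^{-1}.
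\end{equation}
For fixed $\nu>0$, the usual parabolic fixed point argument gives local existence in the weighted spaces used below, and continuation as long as the norms stay finite. This justifies the continuity arguments.

\begin{lemma}\label{lI}
We have $\sum_jW^{|j|}\|(\om-\om^a)_j(t_1)\|\lesssim a$.
\end{lemma}

\begin{proof}
For $t\le t_1$ only $a_J$ is nonzero, and $D_J\sim T^2$ on its support. By non-stationary phase, $\om^a-\Pi\om^a$ and its derivatives are $O(T^{-n})$ for every $n$. We may therefore replace $\om^a$ by $\Pi\om^a$.

Let $E^a=\cL\om^a+u^a\cdot\nabla\om^a$ and $a'=aR^{1-J}$, so that $W^Ja'\sim aR$. Apart from $E_b$ and negligible terms, $E^a$ consists of:
\begin{itemize}
\item $\cL\om_c=O(a'/T)$, in the modes $\pm J$;
\item $u_b\cdot\nabla\om_c+u_c\cdot\nabla\om_b=O(a'R\sigma^{-2}+a'R/T)$, in modes $|j|\le J+1$;
\item $u_c\cdot\nabla\om_c=O(a'^2/T)$, in modes $|j|\le2J$.
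\end{itemize}
Since $t_0=R^3$, this gives $\int_0^{t_1}\sum_jW^{|j|}\|E^a_j\|\,dt\lesssim a$.

We use a norm of Cauchy--Kovalevskaya type,
\[
A(f)=\sum_j\sum_{p\ge0}\big(We^{1-t/t_1}\big)^{|j|}\frac{\lambda(t)^p}{p!}\|\pa_y^pf_j\|_*,\qquad 0<\lambda\le2/T .
\]
Let $A_\infty$ be the same expression with $L^\infty$ norms. Then $A(fv)\lesssim A(f)A_\infty(v)$ and $A_\infty(u_f)\lesssim A(f)$. Bernstein's inequality gives $\int_0^{t_1}A(E^a)\,dt\lesssim a$ and
\begin{gather*}
A_\infty(u^{a,y})\lesssim R^2T^{-1}\sigma^{-2}+aR,\qquad A_\infty(u^{a,x})\lesssim R^2/T,\\
A_\infty(\nabla\om^a)\lesssim R^2\sigma/T+aRT .
\end{gather*}

Let $r=\om-\om^a$, so that $r(0)=0$, and assume $A(r)\le aR$. The operator $\cos y\,\pa_x(1+\Delta^{-1})$ is skew-symmetric for $\jb{\cdot,\cdot}_*$. Its commutators with the $\pa_y^p$ contribute at most $C\lambda A(\pa_xr)$. Hence, with $C'$ independent of $T$,
\begin{align*}
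\frac d{dt}A(r)\le{}&\big(\dot\lambda+C'(R^2T^{-1}\sigma^{-2}+aR)\big)A(\pa_yr)+\big(C'R^2/T-(\ell t_1)^{-1}\big)A(\pa_xr)\\
&+C'(R^2\sigma/T+aRT)A(r)+C'A(E^a).
\end{align*}
Take $\lambda(0)=2/T$ and choose $\dot\lambda$ so that the first coefficient vanishes. The total decrease of $\lambda$ is $O((R^{-1}+RT^{-7/20})/T)$, so $\lambda$ stays positive. The second coefficient is negative, and the third has integral $o(1)$ on $[0,t_1]$. Gr\"onwall's inequality gives $A(r)\lesssim a$, which closes the argument.
\end{proof}

\subsection{Weighted estimates}
Fix $t_2\in[t_1,T_*]$ and put $W(t)=We^{-t/T}\in[e^{-2}W,W]$. For a sequence $x=(x_j(t))$ of nonnegative nondecreasing functions on $[t_1,t_2]$, let
\[
[x]=\sum_j\Big(W(t_2)^{|j|}x_j(t_2)+\frac{|j|}T\int_{t_1}^{t_2}W(t)^{|j|}x_j(t)\,dt\Big).
\]
The following facts come from integration by parts and $|j|\le|j'|+|j-j'|$.
\begin{itemize}
\item[(a)] The $j$-th summand is at least $\sup_tW(t)^{|j|}x_j(t)$. It equals $W(t_1)^{|j|}x_j$ if $x_j$ is constant, and $\int_{t_1}^{t_2}W(t)^{|j|}\dot x_j\,dt$ if $x_j(t_1)=0$ and $x_j$ is absolutely continuous.
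\item[(b)] If $x_j\le\sum_{j'}y_{j'}z_{j-j'}$, then $[x]\le3[y][z]$.
\item[(c)] Shifting the index of a term so that $|j|$ decreases by one multiplies its contribution by at most $C/W$. Shifting so that $|j|$ increases by one multiplies it by at most $CW$.
\end{itemize}
We define
\[
\cX(f)=\big[\|f_j\|_{X_{j\ell}([t_1,t])}\big],\qquad \cK(f)=\big[\|f_j\|_{K_{j\ell}([t_1,t])}\big],\qquad \cX_0(f)=\|f_0\|_{X_0([t_1,t_2])}.
\]
The zero mode does not contribute to $\cK$.

\begin{lemma}\label{lR}
Let $z(t_1)=0$. If $\cL z=\cD f$, then
\[
\cX(z)\le C_0RW^{-1}\cK(f).
\]
If $\cL z=\cU f$, then $z_0=0$ and
\[
\cX(z)\lesssim RW(\cK(f)+\cX_0(f)),\qquad \cK(z)\lesssim R^{-5}W\cX(f).
\]
\end{lemma}

\begin{proof}
We estimate each interaction on $[t_1,t]$ and then use (c). Consider the mode $m=j\ell\neq0$ of $f$, and write $K_j$ for its norm in $K_m$. It produces the sources $e^{-il\sigma\cos y}\Phi$ with $l=\pm\ell$, where
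\[
\Phi=\tfrac RTGu^y_{f,j},\qquad \|G\|_{C^1}\le C\ell T .
\]
So $P\le C\ell RK_j$. Let $h$ be given by Lemma \ref{lT}, with $\rho=1$ and $\sigma$ as time, and let $k=l+m$. Since $|m|\ge\ell$ and $\nu^{1/2}T^{3/2}=R^{-6}$,
\[
\|h\|_{L^\infty L^2}+|k|\|h\|_{L^2H_k^{-1}}\le CRK_j,\qquad \nu^{1/2}\|h\|_{L^2H^1_k}\lesssim R^{-5}K_j .
\]
By Proposition \ref{pST}, the corresponding part of $z$ differs from $h$ by at most $C\|h\|_{Z_k}$ in $X_k$. Its $X_k$ norm is therefore at most $CRK_j$, and its $K_k$ norm is at most $C\|h\|_{Z_k}$. If the interaction raises $|j|$, then $lm>0$, and \eqref{T3} gives
\[
\|h\|_{Z_k}\lesssim(R^{-5}+Rt_1^{-1/2})K_j\lesssim R^{-5}K_j .
\]

For the term $P_0u^x_f\,\pa_x\om_b$, write $X_0=\|f_0\|_{X_0([t_1,t])}$. Now $m=0$ and $\|\Phi\|_{H^1}\lesssim RT^{-1}X_0$. The solution of the transport equation is $h=e^{-il\sigma\cos y}\int_{t_1}^t\Phi\,dt'$. Hence
\[
\|h\|\lesssim RX_0,\qquad \|h\|_{H^1}\lesssim RTX_0,\qquad \|h\|_{H^{-1}}\lesssim RT^{-1}X_0,
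\]
where the last bound uses one integration by parts. Thus $\|h\|_{Z_l}\lesssim R^{-5}X_0$, and we conclude as before.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Let $f=\om-\om_b$ and $r=f-\om_c$. We make the bootstrap assumption $\cX(f)\le aR^4$. By Lemma \ref{lI}, $\cX(f)\lesssim aR$ when $t_2=t_1$.

We first estimate the term $F$ in \eqref{feq}. Let $[\,\cdot\,]_1$ denote the weighted sum $[\,\cdot\,]$ of the $L^1([t_1,t];L^2)$ norms of the modes. Lemma \ref{lB}, \eqref{int} and (b) give
\begin{align*}
[E_b]_1&\lesssim R^4T^{-2},\\
[P_{\neq}u_f^x\,\pa_x\om_b]_1&\lesssim R^2T^{-1/2}\cX(f),\\
[(u_b^y+u_f^y)\pa_yf]_1&\lesssim\nu^{-1/2}\big(R^2T^{-1}t_1^{-3/2}+\cX(f)\big)\cX(f).
\end{align*}
For the remaining term we use (a). The factor $|j|/T$ in the definition of $[\,\cdot\,]$ absorbs the $x$-derivative, and so
\[
[(u_b^x+u_f^x)\pa_xf]_1\lesssim T\big(R^2T^{-1}t_1^{-1}+\cX(f)\big)\cX(f).
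\]
Altogether, $[F]_1\lesssim R^4T^{-2}+R^8T^{-1/10}\cX(f)\lesssim a$.

The function $r$ satisfies
\[
\cL r=-(\cL\om_c+\cD\om_c)-\cD r-\cU f-F .
\]
We apply Proposition \ref{pST} to its nonzero modes and use Lemmas \ref{lC}, \ref{lI} and \ref{lR}. Since $W=2C_0R$ and $R^{-5}W\cX(f)\lesssim a$, we obtain
\[
\cK(r)\le\tfrac12\cK(r)+C_J\ell^{-1}aR+O(a).
\]
For large $T$ this gives
\begin{equation}\label{Kr}
\cK(r)\le C_J\ell^{-1}aR .
\end{equation}
By Lemma \ref{lC}, $\cK(f)\lesssim aR$. The zero mode of \eqref{feq} then gives $\cX_0(f)\lesssim a+\cK(f)\lesssim aR$. The full equation gives
\[
\cX(f)\lesssim aR+R^2(\cK(f)+\cX_0(f))\lesssim aR^3 .
\]
This improves the bootstrap assumption, so \eqref{Kr} holds with $t_2=T_*$.

Now consider the set $|t-S_1|\le1$, $y\in Q_0$. By \eqref{Kr} and (a), the mode $j=1$ of $u_r^y$ has $L^2$ norm at most $C_Ja/\ell^2$ on this set. That of $u_c^y$ is at least $c_Ja/\ell$ by Lemma \ref{lC}, and $u_b^y=O(RT^{-3})$. We fix $\ell$ large in terms of $J$. Then $\|u_{\neq}(t)\|\gtrsim a$ at some time $t\sim T$.

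In the original variables this time satisfies $\tilde t\sim T\ll\nu^{-1/3}$, and $e^{\nu\tilde t}\sim1$. By \eqref{data},
\[
\frac{\|U_{\neq}(\tilde t)\|}{(\nu^{1/3}+\jb{\tilde t}^{-1})\|\om_0\|_{H^s}}\gtrsim T^{1/4}R^{-1-3s}.
\]
By the choice of $\delta$, the right side is much larger than $\nu^{-1/15}=T^{1/5}R^{4/5}$, and $R^{1+3s}T^{-1}\ll\nu^\beta$. This proves the theorem. \qed

\section{Optimality of the regularity and proof of Corollary \ref{cor}}\label{s8}

Theorem \ref{thm1} gives sufficiency. Theorem \ref{thm2}, applied with an exponent between $\beta$ and $1/3$, excludes $\beta<1/3$. It remains to show that \eqref{m1} fails in $H^s$ for $s<2$, however small the data are.

Let $k=1/\kappa$ and $r=\nu^{1/12}$. Put $f(y)=r^{-1/2}\zeta'(y/r)$ with $0\neq\zeta\in C_c^\infty(-1,1)$, and $\om_0=\eta(fe^{ikx}+\cc)$ with $\eta>0$ arbitrarily small. Then
\[
\|f\|\sim1,\qquad \|f\|_{H^s}\lesssim r^{-s},\qquad \|\sin y\,f\|+\|f\|_{H_k^{-1}}\lesssim r .
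\]
For $w=e^{-iktB}f$, both $\|w\|_*$ and $\|Bw\|_*$ are conserved. With $\tilde w=(1+\Delta_k^{-1})w$,
\begin{align*}
\|w\|_*^2-\|Bw\|_*^2&=\|\sin y\,\tilde w\|^2+\jb{-\Delta_k^{-1}w,\tilde w}+\|\cos y\,\tilde w\|_{H_k^{-1}}^2\\
&\sim\|\sin y\,w\|^2+\|w\|_{H_k^{-1}}^2 .
\end{align*}
So $\|w\|\sim1$ and $\|\sin y\,w\|\lesssim r$ at all times. Hence $w$ has norm at least $c$ on the set $|\sin y|\le Cr$.

Take $t=\nu^{-7/18}\le T_1$, so that $\nu t^3=r^{-2}$. On this set $\fg_k\gtrsim1$, and thus $\|\om_L(t)\|\gtrsim\eta$. Proposition \ref{pE} gives $\|\om_e(t)\|\lesssim\nu^{1/3}r^{-2}\eta=\nu^{1/6}\eta$. Therefore $\|\Om_{\neq}\|\gtrsim\eta$ at this time. On the other hand, \eqref{m1} with the $H^s$ norm would give
\[
\|\Om_{\neq}\|\lesssim(\nu^{1/3}+r^2)r^{-s}\eta\lesssim\nu^{(2-s)/12}\eta .
\]
This is impossible for $s<2$ and small $\nu$. \qed

\end{document}
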